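\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage{hyperref}

\newcommand{\bF}{\mathbb{F}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\aSp}{\mathbf{Sp}}
\newcommand{\aG}{\mathbf{G}}
\newcommand{\aQ}{\mathbf{Q}}
\newcommand{\lra}{\longrightarrow}
\newcommand{\eb}{\bar{\varepsilon}}

\theoremstyle{plain}
\newtheorem{MainThm}{Theorem}
\renewcommand{\theMainThm}{\Alph{MainThm}}
\newtheorem{MainCor}[MainThm]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
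\numberwithin{equation}{section}

\title{On the cohomology of Johnson kernels}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We calculate the rational cohomology ring of the Johnson kernel of a closed surface, and of every later term of the Johnson filtration, in a range of degrees growing with the genus. It follows that each of Morita's secondary characteristic classes is non-trivial in large genus.
\end{abstract}
\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $\cM_g$ be the mapping class group of the closed oriented surface $\Sigma_g$, let $\pi := \pi_1(\Sigma_g)$, and write $G = \gamma_1 G \geq \gamma_2 G \geq \cdots$ for the lower central series of a group $G$. This paper is about the \emph{Johnson filtration}
$$\cJ_g^m := \ker\bigl(\cM_g \lra \mathrm{Out}(\pi/\gamma_{m+1}\pi)\bigr).$$
Its first term is the Torelli group $\cI_g$, and its second is the \emph{Johnson kernel} $\cK_g$, which is generated by the Dehn twists along separating curves. We say that a statement holds \emph{in a stable range} if for each $k$ (and each $m$) it holds in degrees $\leq k$ once $g$ is large enough.

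The ring $H^*(\cI_g;\bQ)$ is known in a stable range. Kupers and Randal-Williams \cite{KRW}, and for closed surfaces Randal-Williams \cite{RW}, calculated its algebraic part under a finiteness hypothesis. Gaifullin \cite{Gai} has since verified the hypothesis and shown that the algebraic part is everything. For the Johnson kernel only the first cohomology has been calculated. Dimca and Papadima \cite{DP} showed that it is finite-dimensional, and Dimca, Hain, and Papadima \cite{DHP} determined it; see \cite{MSS} for its composition factors. In degree two Sakasai \cite{Sak} has found the cup products which come from the second Johnson homomorphism.

Morita \cite[Section 6.6]{Mor99} has defined \emph{secondary characteristic classes}
$$d_i \in H^{4i-3}(\cK_g;\bQ), \qquad i \geq 1,$$
which compare two reasons for the vanishing on $\cK_g$ of the Miller--Morita--Mumford class $\kappa_{2i-1}$. The class $d_1$ is the core of the Casson invariant, and is non-zero \cite{Mor91}. He posed the problem of proving that $d_2, d_3, \ldots$ are non-zero too \cite[Problem 6]{Mor06}.

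We will calculate the ring $H^*(\cJ_g^m;\bQ)$ in a stable range for every $m \geq 2$, and locate the $d_i$ in it. The general statement is Theorem \ref{thm:main}; here we give the case $m=2$. Write $V_\lambda$ for the irreducible representation of the algebraic group $\aSp = \aSp_{2g}$ associated to a partition $\lambda$. By Johnson \cite{Joh85} we have $U := H^1(\cI_g;\bQ) \cong V_{1^3}$. There is a unique copy of $V_{2^2}$ in $\Lambda^2 U$, and we set
$$A := \Lambda^* U/(V_{2^2}).$$
Place $\mathrm{Sym}^* U$ in degree 0, and let $\delta$ be the $A$-linear derivation of $A \otimes \mathrm{Sym}^* U$ with $\delta(1 \otimes u) = u \otimes 1$ for $u \in U$. Its cohomology is a regrading of $\mathrm{Tor}^{\Lambda^* U}(A,\bQ)$.

\begin{MainThm}\label{thm:A}
In a stable range there is an isomorphism of graded $\bQ$-algebras
$$H^*(\cK_g;\bQ) \cong H^*(A \otimes \mathrm{Sym}^* U, \delta) \otimes \Lambda[d_1, d_2, d_3, \ldots],$$
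under which the exterior generators are Morita's secondary classes.
\end{MainThm}

The same exterior algebra splits off for every $m$. This solves Morita's problem, in the following stronger form.

\begin{MainCor}\label{cor:B}
Let $m \geq 2$ and $n \geq 1$. For all large enough $g$ the product $d_1 d_2 \cdots d_n$ has non-zero restriction to $\cJ_g^m$.
\end{MainCor}

\subsection{Outline}
The method is that of \cite{RW}. In that paper the transfer is used in place of a section to define modified twisted Miller--Morita--Mumford classes for bundles of closed manifolds, and for surfaces the twisted cohomology of $\cM_g$ is thereby presented as an \emph{algebra} of trivalent graphs. (This builds on work of Kawazumi and Morita \cite{KM}.) Borel's theorem then converts it into the cohomology of the kernel of $\cM_g \to \aSp$.

We replace $\aSp$ by a non-reductive group $\aG$ for which the kernel of $\cM_g \to \aG$ is $\cJ_g^m$. The representations of $\aG$ are iterated extensions of those of $\aSp$, and the connecting maps are given by multiplication by the trivalent vertex. It is therefore the multiplicative information in \cite{RW} that we need, and we recall it in Section \ref{sec:classes}. In Section \ref{sec:twisted} we use it to calculate the cohomology of $\cM_g$ with coefficients in the coordinate ring of $\aG$, and in Section \ref{sec:johnson} we pass to $\cJ_g^m$. With these coefficients all trivalent graphs become zero. In particular the Borel classes do, and this is what produces the $d_i$.

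The passage to $\cJ_g^m$ requires $\cI_g$ to act nilpotently on its cohomology. In degree one this is known from \cite{DHP} and from work of Ershov and He \cite{EH}. We prove it in a stable range in Section \ref{sec:nilp}, which is independent of the other sections.

\section{Characteristic classes}\label{sec:classes}

We always suppose that $g$ is large. We use without comment that $\cM_g$ and $\Sp_{2g}(\bZ)$ are of type $FP_\infty$, and that $\cI_g$ is finitely generated \cite{Joh83}.

\subsection{Modified twisted Miller--Morita--Mumford classes}
Let $\cH := H_1(\Sigma_g;\bQ)$, let $f : \mathcal{E} \to B\cM_g$ be the universal surface bundle, and let $e$ be its vertical Euler class. By \cite[Section 2.2]{RW} exactly one class $\eb \in H^1(\mathcal{E};\cH)$ restricts to coevaluation on the fibre and has $f_!(e \cdot \eb)=0$. One sets
$$\kappa_{\eb^a e^b} := f_!(\eb^a \cdot e^b) \in H^{a+2b-2}(\cM_g;\cH^{\otimes a}), \qquad \kappa_i := \kappa_{e^{i+1}}.$$
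A trivalent graph with $j$ vertices and $s$ legs gives a class in $H^j(\cM_g;\cH^{\otimes s})$: place $\kappa_{\eb^3}$ at each vertex and contract along the edges using the intersection form. We need the following two results.

\begin{enumerate}
\item[(G1)] Each $\kappa_{\eb^a e^b}$ is a linear combination of classes of trivalent graphs \cite[Theorem 5.2]{RW}.
\item[(G2)] For each $s$, in a stable range $H^*(\cM_g;\cH^{\otimes s})$ is the vector space of trivalent graphs with $s$ legs, modulo graphs with a loop and a local relation $IH^{\mathrm{mod}}$ all of whose terms have two vertices \cite[Theorems 3.4 and 5.7]{RW}.
\end{enumerate}

We also need Borel's theorem \cite{Bor, Tsh}. For $\Gamma \leq \Sp_{2g}(\bZ)$ of finite index and $V$ an algebraic representation it gives
\begin{equation}\label{eq:Borel}
H^*(\Gamma;V) \cong \bQ[\sigma_1, \sigma_2, \ldots] \otimes V^{\aSp}
\end{equation}
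in a stable range independent of $\Gamma$ and $V$. Here $\sigma_i \in H^{4i-2}(\Sp_{2g}(\bZ);\bQ)$ is chosen to pull back to $\kappa_{2i-1}$.

\subsection{The algebra of trivalent graphs}
As in Hain's work on relative completion \cite{Hai98}, we treat all coefficients at once by using a coordinate ring. Groups act on coordinate rings by right translation unless we say otherwise. Put
$$T := H^*(\cM_g;\cO(\aSp)).$$
Left translation makes $\aSp$ act on $T$, with $[T \otimes V]^{\aSp} = H^*(\cM_g;V)$. Evaluation at $1 \in \aSp$ gives a ring homomorphism $ev : T \to H^*(\cI_g;\bQ)$.

\begin{proposition}\label{prop:T}
The following hold in a stable range.
\begin{enumerate}[(i)]
\item $T$ is a free $\bQ[\sigma_1, \sigma_2, \ldots]$-module, and $ev$ identifies $T/(\sigma_1, \sigma_2, \ldots)$ with $H^*(\cI_g;\bQ)$.
\item $T$ is unchanged if $\cM_g$ is replaced by its level 3 subgroup.
\item The isomorphism $ev^{-1} : U \to T^1$ extends to an isomorphism $A \to T$.
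\end{enumerate}
\end{proposition}

\begin{proof}
By \cite{Gai} the representation $H^q(\cI_g;\bQ)$ is finite-dimensional and algebraic for $q \leq g-2$. So by \eqref{eq:Borel} the Serre spectral sequence of $\cI_g \to \cM_g \to \Sp_{2g}(\bZ)$ with coefficients in $\cO(\aSp)$ has
$$E_2 = \bQ[\sigma_1, \sigma_2, \ldots] \otimes H^*(\cI_g;\bQ)$$
in a stable range. The level 3 subgroup gives the same page, which proves (ii). By \cite[Theorem 4.1]{RW}, combined with \cite{Gai}, the ring $H^*(\cI_g;\bQ)$ is generated in a stable range by the components of the $\kappa_{\eb^a e^b}$ (see \cite[Section 1.3]{Gai} concerning the range). These come from $T$, so the spectral sequence collapses, which proves (i). By (G1) it also follows that $\Lambda^* U \to T$ is onto.

Hain \cite{Hai97} has shown that the kernel of $\Lambda^2 U \to H^2(\cI_g;\bQ)$ is $V_{2^2} \oplus V_0$. By (i) the kernel of $\Lambda^2 U \to T^2$ is then $V_{2^2}$. We obtain a surjection $A \to T$ which is bijective in degrees $\leq 2$. By the first fundamental theorem of invariant theory, trivalent graphs span $[A \otimes \cH^{\otimes s}]^{\aSp}$. The relations of (G2) hold there, because they are obtained from relations in degrees $\leq 2$ by multiplying and contracting. So by (G2) the map $[A^j \otimes \cH^{\otimes s}]^{\aSp} \to [T^j \otimes \cH^{\otimes s}]^{\aSp}$ is injective for large $g$. As $A^j$ only contains $V_\lambda$ with $|\lambda| \leq 3j$, the finitely many cases $s \leq 3j$ show that $A^j \to T^j$ is injective.
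\end{proof}

\subsection{Secondary classes}\label{sec:secondary}
For a finite-dimensional representation $V$ of a group $G$, let $\Omega^*(G;V)$ denote Sullivan's polynomial forms on the nerve of $G$ with coefficients in $V$. We extend this to unions of finite-dimensional representations by taking colimits. It is exact in $V$, and is a commutative differential graded algebra if $V$ is a commutative algebra. It calculates $H^*(G;V)$ if $V$ is finite-dimensional or $G$ is of type $FP_\infty$. A form of positive degree which is pulled back from a quotient $G/N$ restricts to zero on $N$.

The restriction of $\kappa_{\eb^3}$ to $\cI_g$ is a homomorphism to a rational vector space, so it vanishes on $\cK_g$ \cite{Joh85}. Thus $\kappa_{\eb^3}$ is pulled back from a class $\tau \in H^1(\cM_g/\cK_g;\cH^{\otimes 3})$. By (G1) some linear combination of contractions of $\tau^{4i-2}$ pulls back to $\kappa_{2i-1}$. Represent it by a form $c_i \in \Omega^{4i-2}(\cM_g/\cK_g;\bQ)$, and represent $\sigma_i$ by a form of the same name on $\Sp_{2g}(\bZ)$. On $\cM_g$ we may then write
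\begin{equation}\label{eq:beta}
c_i - \sigma_i = \mathrm{d}\beta_i.
\end{equation}
The left-hand side restricts to zero on $\cK_g$, and one defines $d_i := [\beta_i|_{\cK_g}]$. Integrating forms over simplices turns this into Morita's definition \cite[Definition 5]{Mor06}. Our results hold however the choices are made.

\section{Twisted cohomology of mapping class groups}\label{sec:twisted}

Fix $m \geq 2$, and write $N := \cJ_g^m$ and $Q := \cI_g/N$. As $\gamma_m \cI_g \leq N \leq \cK_g$, the group $Q$ is finitely generated and nilpotent, with $H^1(Q;\bQ) = U$.

\subsection{The coefficients}
Let $\mathfrak{p}$ be the Mal'cev Lie algebra of $\pi/\gamma_{m+1}\pi$. Let $\aQ \leq \aG$ be the Zariski closures of the images of $\cI_g \leq \cM_g$ in the algebraic group $\mathbf{Out}(\mathfrak{p})$. The following is well known, cf.\ \cite{Hai97}.

\begin{lemma}
The group $\aQ$ is the Mal'cev completion of $Q$, and $\aG/\aQ = \aSp$.
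\end{lemma}

\begin{proof}
Automorphisms of $\mathfrak{p}$ which are trivial on $\cH = H_1(\mathfrak{p})$ are unipotent, so $\aQ$ is unipotent. Every rational point of the Mal'cev completion of $\pi/\gamma_{m+1}\pi$ has a power in $\pi/\gamma_{m+1}\pi$, so the kernel of $Q \to \aQ(\bQ)$ is torsion, and hence finite. The image is finitely generated and Zariski dense, which gives the first claim.

The group $\aG/\aQ$ is an extension of $\aSp$ by a unipotent group, and $\Sp_{2g}(\bZ)$ is dense in it. If the unipotent group were non-trivial then $\Sp_{2g}(\bZ)$ would be dense in some $V \rtimes \aSp$ with $V \neq 0$. This is impossible, as $H^1(\Sp_{2g}(\bZ);V)=0$.
\end{proof}

Let $I \subset \bQ[Q]$ be the augmentation ideal. We use two standard properties of the Mal'cev completion. Firstly, $\cO(\aQ)$ is the union of the subspaces $(\bQ[Q]/I^{w+1})^\vee$, and these form a multiplicative filtration. Secondly, by Nomizu's theorem and the polynomial Poincar\'e lemma,
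\begin{equation}\label{eq:Nomizu}
H^*(Q;\cO(\aQ)) = \bQ, \text{ in degree } 0.
\end{equation}
Write
$$R = \bigoplus_{w \geq 0} R_w, \qquad R_w := (I^w/I^{w+1})^\vee$$
for the associated graded algebra of $\cO(\aQ)$, placed in cohomological degree 0. Let $\{u_\alpha\}$ be a basis of $R_1 = U$ and $\{x_\alpha\}$ be the dual basis of $I/I^2$. Define a derivation of $A \otimes R$ by
\begin{equation}\label{eq:delta}
\delta(a \otimes r) := \sum_\alpha u_\alpha a \otimes r(- \cdot x_\alpha).
\end{equation}
When $m=2$ we have $R = \mathrm{Sym}^* U$, and this is the complex of Theorem \ref{thm:A}. In general $R$ is the graded dual of the enveloping algebra of $\mathrm{gr}(Q) \otimes \bQ$. By \cite{Hai97} the latter is the Lie algebra of outer derivations of $\mathrm{gr}(\pi) \otimes \bQ$ generated by $V_{1^3}$, truncated to degrees $<m$. Thus $(A \otimes R,\delta)$ is given by symplectic linear algebra.

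Let $F_w \subset \cO(\aG)$ consist of the functions $\varphi$ with $\varphi(v \cdot -)=0$ for all $v \in I^{w+1}$. This subspace is preserved by right translation, and $\varphi \mapsto (v \mapsto \varphi(v \cdot -))$ defines a map
\begin{equation}\label{eq:gr}
F_w/F_{w-1} \lra \cO(\aSp) \otimes R_w
\end{equation}
which is $\cM_g$-equivariant for the trivial action on $R_w$. A Levi decomposition $\aG = \aQ \cdot \aSp$ identifies $F_w$ with $(\bQ[Q]/I^{w+1})^\vee \otimes \cO(\aSp)$. So the $F_w$ form an exhaustive multiplicative filtration, and the maps \eqref{eq:gr} give an isomorphism of algebras.

\subsection{The degeneration theorem}

\begin{theorem}\label{thm:twisted}
In a stable range the algebra $H^*(\cM_g;\cO(\aG))$ has a filtration with associated graded algebra $H^*(A \otimes R,\delta)$. If it is finite-dimensional in this range, then it is isomorphic there to its associated graded algebra.
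\end{theorem}

The use of Frobenius in the proof is modelled on Deligne's proof of formality \cite[Section 5.3]{Del}.

\begin{proof}
By \eqref{eq:gr} there is a multiplicative spectral sequence
$$E_1^{j,w} = T^j \otimes R_w \Longrightarrow H^j(\cM_g;\cO(\aG)), \qquad \partial_t : E_t^{j,w} \lra E_t^{j+1,w-t}.$$
It converges because the filtration is exhaustive and bounded below. By Proposition \ref{prop:T} (iii) we have $E_1 = A \otimes R$ in a stable range.

We first identify $\partial_1$, which is a $T$-linear derivation. Restricting from $\cM_g$ to $\cI_g$ and from $\aG$ to $\aQ$ shows that $ev \circ \partial_1 : R_1 \to U$ is the connecting map of $\bQ \to (\bQ[Q]/I^2)^\vee \to R_1$, which is the identity. For $v \in I^{w-1}$ the map $\varphi \mapsto \varphi(v \cdot -)$ is a morphism of extensions $F_w/F_{w-2} \to F_1$. It shows that for $r \in R_w$ the value of $\partial_1(r) \in T^1 \otimes R_{w-1}$ on $v$ is $\partial_1(r(v \cdot -))$. Hence $\partial_1 = \delta$.

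Next we construct a Galois action. By Proposition \ref{prop:T} (ii) we may replace $\cM_g$ by its level 3 subgroup $\Gamma$. The moduli space $Y$ of curves with symplectic level 3 structure is a smooth variety over a number field $K$, and $Y(\mathbb{C}) \simeq B\Gamma$. After enlarging $K$ we choose a $K$-point of $Y$, corresponding to a curve $C$. This gives $\pi_1^{\text{\'et}}(Y) = \hat{\Gamma} \rtimes \mathrm{Gal}_K$. For a prime $\ell$, the monodromy of the universal curve is a continuous homomorphism
$$\rho : \hat{\Gamma} \rtimes \mathrm{Gal}_K \lra \mathbf{Out}(\mathfrak{p})(\bQ_\ell).$$
As $\aG$ is connected, the Zariski closure of $\rho(\hat{\Gamma})$ is $\aG_{\bQ_\ell}$. So $\rho(\mathrm{Gal}_K)$ normalises this group and its unipotent radical. The formula
$$((\gamma\theta) \varphi)(x) := \varphi\bigl(\rho(\theta)^{-1} x \rho(\gamma)\rho(\theta)\bigr), \qquad \gamma \in \hat{\Gamma},\ \theta \in \mathrm{Gal}_K,$$
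therefore makes $\cO(\aG) \otimes \bQ_\ell$ into a union of lisse sheaves on $Y$, compatibly with its product and filtration. By Artin's comparison theorem $\mathrm{Gal}_K$ acts multiplicatively on the spectral sequence tensored with $\bQ_\ell$, and on its abutment. Its action on $E_1^{0,*} = R \otimes \bQ_\ell$ is induced by conjugation on $\aQ_{\bQ_\ell}$.

Fix an embedding $\overline{\bQ}_\ell \subset \mathbb{C}$. Let $\theta$ be a Frobenius element at a prime not dividing $\ell$ where $C$ has good reduction. By Weil's theorem its eigenvalues on $\cH \otimes \bQ_\ell$ all have the same absolute value $\nu^{-1} \neq 1$. The Johnson homomorphism identifies the abelianisation of $\aQ$ with a subquotient of $\mathrm{Hom}(\cH,\Lambda^2\cH)$, compatibly with conjugation. So the eigenvalues of $\theta$ on $R_1$ have absolute value $\nu$, and via $\partial_1$ so do those on $T^1$. Now $R_w$ embeds into $R_1^{\otimes w}$, and in a stable range $T^j$ is a quotient of $(T^1)^{\otimes j}$. Thus the eigenvalues on $E_1^{j,w}$ have absolute value $\nu^{j+w}$. The differential $\partial_t$ changes $j+w$ by $1-t$, so it vanishes for $t \geq 2$. This proves the first claim.

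Let $B$ be the quotient of $H^*(\cM_g;\cO(\aG))$ by all degrees above the range in question, and suppose it is finite-dimensional. Grouping the generalised eigenspaces of $\theta$ by absolute value gives a multiplicative splitting of the filtration of $B \otimes \overline{\bQ}_\ell$. So the $\bQ$-scheme of multiplicative splittings is non-empty. It is then a torsor for the group of filtered automorphisms of $B$ which induce the identity on $\mathrm{gr}(B)$. This group is unipotent, so the torsor has a rational point.
\end{proof}

\section{Cohomology of Johnson subgroups}\label{sec:johnson}

We keep the notation of Section \ref{sec:twisted}. The following contains Theorem \ref{thm:A} and Corollary \ref{cor:B}.

\begin{theorem}\label{thm:main}
For each $m \geq 2$, in a stable range there is an isomorphism of graded $\bQ$-algebras
$$H^*(\cJ_g^m;\bQ) \cong H^*(A \otimes R,\delta) \otimes \Lambda[d_1, d_2, \ldots],$$
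under which the exterior generators are the restrictions of Morita's classes.
\end{theorem}

We deduce it from the next result, whose proof is postponed to Section \ref{sec:nilp}. An action of a group is \emph{nilpotent} if some power of the augmentation ideal acts as zero.

\begin{theorem}\label{thm:nilp}
If $g \geq 3m(k+2)$ then $H_k(\cJ_g^m;\bZ)$ is finitely generated and $\cI_g$ acts nilpotently on it.
\end{theorem}

\subsection{A model}
Adjoin exterior generators $y_i$ of degree $4i-3$ with $\mathrm{d}y_i = \sigma_i$, and consider the maps of differential graded algebras
\begin{equation}\label{eq:Phi}
\Omega^*(\cM_g;\cO(\aG)) \otimes \Lambda[y_1, y_2, \ldots] \lra \Omega^*(\cI_g;\cO(\aQ)) \lra \Omega^*(N;\bQ).
\end{equation}
The first is given by restriction and $y_i \mapsto 0$, which is allowed because the form $\sigma_i$ restricts to zero on $\cI_g$. The second is given by restriction and evaluation at $1 \in \aQ$.

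\begin{lemma}\label{lem:model}
Both maps \eqref{eq:Phi} are isomorphisms on cohomology in a stable range.
\end{lemma}

\begin{proof}
The first map respects the filtrations of the coefficients. On the $w$th graded piece it is the tensor product of $R_w$ with
$$\Omega^*(\cM_g;\cO(\aSp)) \otimes \Lambda[y_1, y_2, \ldots] \lra \Omega^*(\cI_g;\bQ).$$
Filtering the source by the number of $y$'s gives a spectral sequence which starts with the Koszul complex of the elements $\sigma_i \in T$. So this map is an isomorphism on cohomology in a stable range, by Proposition \ref{prop:T} (i). The range does not depend on $w$, so the mapping cone of the first map of \eqref{eq:Phi} is also acyclic in a stable range.

For the second map, consider the Serre spectral sequences of $N \to \cI_g \to Q$ with coefficients in the finite-dimensional subrepresentations of $\cO(\aQ)$. Their colimit has
$$E_2^{p,q} = H^p(Q; H^q(N;\bQ) \otimes \cO(\aQ)).$$
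Let $V$ be a finite-dimensional nilpotent representation of $Q$. By \eqref{eq:Nomizu} and induction on $\dim V$, the groups $H^p(Q;V \otimes \cO(\aQ))$ vanish for $p>0$, and for $p=0$ are identified with $V$ by evaluation at 1. By Theorem \ref{thm:nilp} this applies to $V = H^q(N;\bQ)$ in a stable range, which gives the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By \eqref{eq:Nomizu} and a Levi decomposition we have $H^*(Q;\cO(\aG)) = \cO(\aSp)$, in degree 0. Hence
$$H^1(\cM_g/N;\cH^{\otimes 3} \otimes \cO(\aG)) = H^1(\Sp_{2g}(\bZ);\cH^{\otimes 3} \otimes \cO(\aSp)) = 0.$$
So the class $\tau$ of Section \ref{sec:secondary} vanishes once it is pulled back to $\cM_g/N$ and its coefficients are extended along $\bQ \to \cO(\aG)$. The same is then true of contractions of its powers, and we may write
$$c_i = \mathrm{d}\eta_i \quad\text{with}\quad \eta_i \in \Omega^{4i-3}(\cM_g/N;\cO(\aG)).$$
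By \eqref{eq:beta} the elements $z_i := y_i + \beta_i - \eta_i$ are closed. Using them as generators in place of the $y_i$ identifies the source of \eqref{eq:Phi} with the tensor product of $\Omega^*(\cM_g;\cO(\aG))$ and the algebra $\Lambda[z_1, z_2, \ldots]$ with zero differential. The composition \eqref{eq:Phi} kills $y_i$ and $\eta_i$, so it sends $z_i$ to $\beta_i|_N$. Lemma \ref{lem:model} now gives
$$H^*(\cM_g;\cO(\aG)) \otimes \Lambda[d_1, d_2, \ldots] \overset{\sim}\lra H^*(N;\bQ)$$
in a stable range. The first factor is finite-dimensional in this range by Theorem \ref{thm:nilp}, so Theorem \ref{thm:twisted} identifies it with $H^*(A \otimes R,\delta)$.
\end{proof}

\begin{example}
Let $m=2$. The Koszul complex $\Lambda^* U \otimes \mathrm{Sym}^* U$ has no cohomology in positive degrees. The long exact sequence for its quotient $A \otimes \mathrm{Sym}^* U$ therefore gives
$$H^1(\cK_g;\bQ) \cong \bQ\{d_1\} \oplus \ker\bigl(V_{2^2} \otimes \mathrm{Sym}^* U \to \Lambda^3 U \otimes \mathrm{Sym}^* U\bigr).$$
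This is dual to the description of $H_1(\cK_g;\bQ)$ in \cite{DHP}.
\end{example}

\section{Nilpotence}\label{sec:nilp}

It remains to prove Theorem \ref{thm:nilp}. The main step is Proposition \ref{prop:vanish}, which says that the Torelli group has no homology in a stable range with coefficients in a non-trivial central character. We will show that such homology is supported on subsurfaces whose complement still detects the character. For this we need to remove handles on which a given linear functional is non-zero.

\subsection{Complexes of tethered tori}
Let $S$ be a compact connected oriented surface of genus $g(S)$, and let $J$ be a non-empty finite union of open intervals in one component of $\partial S$. A \emph{tethered subsurface} of genus $h$ is an embedding into $S$ of the genus $h$ surface $\Sigma_h^1$ with one boundary component, together with an arc joining its boundary to $J$, taken up to isotopy. When $h=1$ we call it a \emph{torus}. Systems of disjoint tethered subsurfaces of genus $h$ are the simplices of a complex $\mathcal{TS}_h(S)$. Putman \cite[Theorem D]{Put} has shown that for $g(S) \geq h$
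\begin{equation}\label{eq:Putman}
\mathcal{TS}_h(S) \text{ is } \tfrac{g(S)-(2h+1)}{h+1}\text{-connected}.
\end{equation}

For a system $\sigma$ let $S_\sigma$ be the complement of a regular neighbourhood of $\sigma$, equipped with what is left of $J$. As in \cite{HV, Put} we identify systems disjoint from $\sigma$ with systems in $S_\sigma$. We also use that finitely many vertices have representatives which are disjoint whenever the vertices are adjacent.

\begin{definition}
Fix a prime $p$ and an integer $l \geq 1$. A \emph{marking} of $S$ is a surjection $\mu : H_1(S;\bF_p) \to \bF_p^l$ which vanishes on the boundary curves. A torus is \emph{null} if $\mu$ vanishes on its homology, and is \emph{charged} if $\mu$ maps its homology onto the line $\bF_p \oplus 0$. Let $X(S)$ be the complex of those systems $\sigma$ of charged tori for which $\mu$ remains surjective on $S_\sigma$.
\end{definition}

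We make three observations.
\begin{enumerate}[(a)]
\item The image of $\mu$ is not changed by removing a null torus, or by cutting along an arc which joins distinct boundary components.

\item Each tethered subsurface of genus $l+1$ contains a null torus. Indeed, on this subsurface $\mu$ is given by intersecting with $l$ integral classes. These lie in a symplectic summand of genus $l$, whose complement is realised by a torus.

\item Let $a$ be a non-separating curve in a null torus, so that $S$ cut along $a$ is a marked surface $S_a$. Then $X(S)$ has a vertex $v$ which is a thickening of $a \cup b \cup t$, for a curve $b$ meeting $a$ once and a tether $t$. To see this, start with any $b$ and regard it as an arc in $S_a$. Dragging one copy of $a$ around a loop in $S_a$ changes $\mu(b)$ by the value of $\mu$ on that loop, so we can arrange that $\mu(b) = (1,0,\ldots,0)$. The surface $S_v$ is obtained from $S_a$ by cutting along $b$ and then $t$, so it is marked by (a).
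\end{enumerate}

\begin{lemma}\label{lem:arc}
Let $S'$ be obtained from a marked surface $S$ by cutting along an arc $\alpha$, which joins a boundary component $C$ disjoint from $J$ to a different boundary component. Let $n \geq 0$, and suppose that $X(S'')$ is $(n-1)$-acyclic for all marked surfaces $S''$ of genus $g(S)-1$. Then $\tilde{H}_n(X(S')) \to \tilde{H}_n(X(S))$ is onto.
\end{lemma}

\begin{proof}
Let $z$ be a reduced $n$-cycle. Represent each of its vertices by a spine, that is, by a tethered wedge of two circles. Choose the spines to be disjoint for adjacent vertices, and to meet $\alpha$ transversely in distinct points. If none meets $\alpha$ then $z$ comes from $X(S')$, by (a).

Otherwise let $u$ be the spine which meets $\alpha$ closest to $C$, and let $\alpha_0$ be the segment from that point to $C$. Push $u$ along $\alpha_0$ and across $C$, to obtain a spine $u'$ meeting $\alpha$ in one fewer point. It is charged because $\mu(C)=0$. Let $S''$ be the complement of a thin neighbourhood of $u \cup \alpha_0 \cup C$ which contains $u'$. This surface has genus $g(S)-1$, and contains the spines adjacent to $u$ in $z$. For a system $\sigma$ in $S''$, the images of $\mu$ on $S''_\sigma$, $S_{u \cup \sigma}$, and $S_{u' \cup \sigma}$ agree by (a). So $S''$ is marked, and $X(S'')$ maps to the links of both $u$ and $u'$.

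Write $z = u * y + z_1$, where $z_1$ does not involve $u$. Then $y$ is a reduced $(n-1)$-cycle of $X(S'')$, so it bounds there. Thus $z$ is homologous to $u' * y + z_1$. This cycle is represented by spines having fewer intersections with $\alpha$, and we repeat the process.
\end{proof}

The next argument uses a device of Hatcher--Vogtmann \cite{HV} and Putman \cite{Put}: one enlarges the complex by big subsurfaces, and then shrinks them.

\begin{proposition}\label{prop:conn}
If $n \geq -1$ and $g(S) \geq (l+2)(n+2)$ then $X(S)$ is $n$-acyclic.
\end{proposition}

\begin{proof}
We use induction on $n$. The complex is non-empty by (b) and (c), so let $n \geq 0$. We must show that $\tilde{H}_n(X(S))=0$.

If $K_0$ is a full subcomplex of a complex $K$, we can filter $K$ by the number of vertices of a simplex which lie outside $K_0$. The $s$th quotient is a wedge of $s$-fold suspensions of the complexes $\mathrm{lk}(\sigma) \cap K_0$, where $\sigma$ runs over the simplices with $s$ vertices, all outside $K_0$.

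Let $K^{\mathrm{big}}$ be the complex whose simplices are disjoint unions of a simplex of $X(S)$ and a simplex of $\mathcal{TS}_{l+1}(S)$, either of which may be empty. Define $K^{\mathrm{null}}$ in the same way, with systems of null tori in place of simplices of $\mathcal{TS}_{l+1}(S)$. Filter $K^{\mathrm{big}}$ relative to $\mathcal{TS}_{l+1}(S)$, which is $n$-acyclic by \eqref{eq:Putman}. The links which occur in the $s$th quotient are the $\mathcal{TS}_{l+1}(S_\sigma)$ with $g(S_\sigma) = g(S)-s$, and these are $(n-s)$-acyclic. So $K^{\mathrm{big}}$ is $n$-acyclic. By (b) we may choose a null torus in each vertex of $\mathcal{TS}_{l+1}(S)$. This gives a simplicial map $K^{\mathrm{big}} \to K^{\mathrm{null}}$ which is the identity on $X(S)$. Hence $\tilde{H}_n(X(S)) \to \tilde{H}_n(K^{\mathrm{null}})$ is zero.

Now filter $K^{\mathrm{null}}$ relative to $X(S)$. By (a) the links are the $X(S_\sigma)$, for $\sigma$ a system of $s$ null tori. If $s \geq 2$ then $g(S)-s \geq (l+2)(n+3-s)$, so $\tilde{H}_{n+1-s}(X(S_\sigma))=0$ by induction. Thus only the first quotient contributes to $H_{n+1}(K^{\mathrm{null}},X(S))$. It follows that $\tilde{H}_n(X(S))$ is spanned by the images of the $\tilde{H}_n(X(S_u))$, for $u$ a null torus.

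Given $u$, choose $a$ and $v$ as in (c). The map $X(S_u) \to X(S)$ factors through $X(S_a)$. As $g(S)-2 \geq (l+2)(n+1)$, by induction we may apply Lemma \ref{lem:arc} to the arcs $b$ and $t$ in turn. So $\tilde{H}_n(X(S_v)) \to \tilde{H}_n(X(S_a))$ is onto. But $X(S_v) \to X(S)$ lands in the star of $v$, so is nullhomotopic.
\end{proof}

\subsection{A vanishing theorem}
Write $\cI(B)$ for the Torelli group of a surface $B \cong \Sigma_h^1$, and $\cI_g^1 := \cI(\Sigma_g^1)$.

\begin{proposition}\label{prop:vanish}
Let $\cI$ be $\cI_g^1$ or $\cI_g$, let $c \geq 1$, and let $\Bbbk$ be a commutative local ring. Let $\zeta : \gamma_c\cI/\gamma_{c+1}\cI \to \Bbbk^\times$ be a homomorphism which is non-trivial modulo the maximal ideal, and let $M$ be a $\Bbbk[\cI]$-module on which $\gamma_c\cI$ acts through $\zeta$. Then $H_k(\cI;M)=0$ for $g \geq 3(c+1)(k+2)$.
\end{proposition}

\begin{proof}
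We first treat $\cI_g^1$, by induction on $k$. Put $r := 3c$, so that $g \geq (r+3)(k+2)$. The image of $\zeta$ in the units of the residue field is a non-trivial finitely generated abelian group, so it surjects onto some $\bF_p$. This gives a non-zero homomorphism $\bar{\zeta} : \gamma_c\cI/\gamma_{c+1}\cI \to \bF_p$ such that $\zeta(f)-1$ is a unit whenever $\bar{\zeta}(f) \neq 0$.

Let $B \cong \Sigma_h^1$ be a subsurface of $\Sigma_g^1$. If $p$ is odd put $W(B) := H_1(B;\bF_p)$. If $p=2$ let $W(B)$ be the space of affine functions on the set of quadratic refinements of the intersection form of $H_1(B;\bF_2)$. In both cases $W := W(\Sigma_g^1)$ has a surjection $w \mapsto \bar{w}$ to $H_1(\Sigma_g^1;\bF_p)$, and $W(B)$ is the preimage of $H_1(B;\bF_p)$.

For $h \geq 3$ Johnson \cite{Joh85} identifies $H_1(\cI(B);\bF_p)$ with $\Lambda^3 W(B)$ if $p$ is odd, and with the polynomial functions of degree $\leq 3$ on the set of quadratic refinements if $p=2$. So there are surjections $W(B)^{\otimes 3} \to H_1(\cI(B);\bF_p)$, compatible with inclusions of subsurfaces. Composing with the $c$-fold commutator and with $\bar{\zeta}$ gives a non-zero multilinear form
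$$\phi : W^{\otimes r} \lra \bF_p.$$
Call $B$ \emph{visible} if it has genus at least 3 and $\phi$ is non-zero on $W(B)^{\otimes r}$. In that case $\bar{\zeta}$ is non-zero on $\gamma_c\cI(B)$.

\medskip
\noindent\textbf{Claim.} Let $B$ be visible of genus $> g-r$, and let $\lambda$ be a non-zero functional on $H_1(B;\bF_p)$. Then $H_k(\cI(B);M)$ is spanned by the images of the $H_k(\cI(B_v);M)$, where $v$ runs over the tori in $B$ such that $B_v$ is visible and $\lambda$ is non-zero on the homology of $v$.
\medskip

Write $\lambda = \langle x, - \rangle$ using the intersection form, and choose $w_1, \ldots, w_r \in W(B)$ with $\phi(w_1, \ldots, w_r) \neq 0$. A vector space is not the union of two proper subspaces. So for $i = 1, \ldots, r$ in turn we can change $w_i$, keeping the value of $\phi$ non-zero, to make $\bar{w}_i$ independent of $x, \bar{w}_1, \ldots, \bar{w}_{i-1}$. Then
$$\mu := (\langle x,-\rangle, \langle \bar{w}_1,-\rangle, \ldots, \langle \bar{w}_r,-\rangle)$$
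is a marking of $B$ with $l = r+1$. Take $J$ to be a single interval. By Proposition \ref{prop:conn} the complex $X(B)$ is $(k-1)$-acyclic.

The group $\cI(B)$ acts on $X(B)$. The stabiliser of a simplex $\sigma$ fixes its vertices, as they are ordered along $J$, and so is $\cI(B_\sigma)$. There is a spectral sequence
$$E^1_{s,q} = \bigoplus_{[\sigma],\ \dim\sigma = s} H_q(\cI(B_\sigma);M) \Longrightarrow H^{\cI(B)}_{s+q}(X(B);M),$$
whose abutment surjects onto $H_k(\cI(B);M)$ in degree $k$. Charged tori are orthogonal to the $\bar{w}_i$, so all the $w_i$ lie in $W(B_\sigma)$. Thus $B_\sigma$ is visible for $s \leq k$. For $1 \leq s \leq k$ its genus is at least $g-r-s \geq (r+3)(k-s+2)$, so $E^1_{s,k-s}=0$ by induction. Hence $E^1_{0,k}$ surjects onto $H_k(\cI(B);M)$. As $\lambda$ is non-zero on each charged torus, this proves the Claim.

Say that a visible $B$ has \emph{level} $i$ if it has genus $g-i$ and there are $w_1, \ldots, w_r \in W$ with $\phi(w_1, \ldots, w_r) \neq 0$ and with $\bar{w}_1, \ldots, \bar{w}_i$ orthogonal to $H_1(B;\bF_p)$. The whole surface has level 0. Suppose $B$ has level $i<r$. Let $W' \subset W$ be the preimage of $H_1(B;\bF_p)^\perp$, and consider the non-zero functional
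$$\lambda := \phi(w_1, \ldots, w_i, -, w_{i+2}, \ldots, w_r) : W \lra \bF_p.$$
If $\lambda$ is non-zero on $W'$ then we may take $w_{i+1} \in W'$, and we apply the Claim with an arbitrary functional. Otherwise $\lambda$ descends to $W/W' = H_1(B;\bF_p)$ and we apply the Claim to it; for each torus $v$ which occurs we may then take $w_{i+1} \in W(v)$. In either case the surfaces $B_v$ have level $i+1$.

Therefore $H_k(\cI_g^1;M)$ is spanned by the images of the $H_k(\cI(B);M)$ with $B$ of level $r$. Such a $B$ is disjoint from a subsurface $B' \cong \Sigma_r^1$ whose homology is the orthogonal complement of that of $B$, and $B'$ is visible by the definition of level. Choose $f \in \gamma_c\cI(B')$ with $\bar{\zeta}(f) \neq 0$. Conjugation by $f$, together with its action on $M$, induces the identity of $H_k(\cI_g^1;M)$. As $f$ centralises $\cI(B)$, on the image of $H_k(\cI(B);M)$ the same map is multiplication by $\zeta(f)$. Since $\zeta(f)-1$ is a unit this image is zero. This finishes the case of $\cI_g^1$.

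For $\cI_g$ we again use induction on $k$. The kernel of $\cI_g^1 \to \cI_g$ is the fundamental group of the unit tangent bundle of $\Sigma_g$. By the Gysin sequence its homology with coefficients in $M$ is an extension of subquotients of $H_*(\Sigma_g;\bZ) \otimes M$, and on these $\gamma_c\cI_g$ acts through $\zeta$. So the Serre spectral sequence has $E^2_{s,q}=0$ for $s<k$. Thus $H_k(\cI_g;M)$ is a quotient of $H_k(\cI_g^1;M)=0$.
\end{proof}

\subsection{Finite generation over the group ring}
Write $\gamma_m := \gamma_m\cI_g$, $P := \cI_g/\gamma_m$, and $D := \cM_g/\gamma_m$. We adapt the argument of Gaifullin \cite{Gai}, who treats the case $P=1$. It uses the following two results; see \cite[Sections 1.6 and 3]{Gai} for these formulations.
\begin{enumerate}[(i)]
\item (Minahan) For primitive $x \in H_1(\Sigma_g;\bZ)$, the complex $\mathcal{C}_x$ of systems of disjoint simple closed curves in the homology class $x$ is $(g-3)$-acyclic.
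\item (Tavgen) There are primitive classes $x_1, \ldots, x_n$ whose transvections satisfy $\Sp_{2g}(\bZ) = \langle t_{x_1} \rangle \cdots \langle t_{x_n} \rangle$.
\end{enumerate}
Recall also that the integral group ring of a polycyclic group is Noetherian.

\begin{proposition}\label{prop:fg}
If $k \leq g-3$ then $H_k(\gamma_m;\bZ)$ is a finitely generated $\bZ[P]$-module.
\end{proposition}

\begin{proof}
Let $D_x \leq D$ be the preimage of $\langle t_x \rangle$, which is polycyclic. Call a $D_x$-module \emph{tame} if all its finitely generated submodules are finitely generated over $\bZ[P]$. As $\bZ[P]$ and $\bZ[D_x]$ are Noetherian, tame modules are closed under sums, subquotients, and extensions.

The ordered chains on $\mathcal{C}_x$ give a spectral sequence of $D_x$-modules, which by (i) converges to $H_*(\gamma_m;\bZ)$ in degrees $\leq g-3$. Its first page is a sum of homology groups of stabilisers in $\gamma_m$ of tuples $(a_0, \ldots, a_s)$ of curves. The Dehn twist along $a_0$ fixes such a tuple and centralises its stabiliser, so it fixes each element $v$ of the corresponding summand. This twist and $P$ generate $D_x$, so $\bZ[D_x]v = \bZ[P]v$. Thus the first page is tame, and hence so is $H_k(\gamma_m;\bZ)$. By (ii) we have $D = D_{x_1} \cdots D_{x_n}$. It follows that each finitely generated $D$-submodule of $H_k(\gamma_m;\bZ)$ is finitely generated over $\bZ[P]$.

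It remains to show that $H_k(\gamma_m;\bZ)$ is finitely generated over $\bZ[D]$. By induction on $k$ we may suppose that for $j<k$ the module $V := H_j(\gamma_m;\bZ)$ is finitely generated over $\bZ[P]$, and so is of type $FP_\infty$ over it. Then $V \otimes \bZ[\Sp_{2g}(\bZ)] \cong \mathrm{Ind}_P^D V$ is of type $FP_\infty$ over $\bZ[D]$. Tensoring $V$ with a finite type free resolution for $\Sp_{2g}(\bZ)$ shows that $V$ is too. A finite type free resolution for $\cM_g$ gives a complex of finitely generated free $\bZ[D]$-modules with homology $H_*(\gamma_m;\bZ)$. Its homology below degree $k$ is of type $FP_\infty$. Working upwards, so are its boundaries in degrees $<k$ and its cycles in degrees $\leq k$. In particular its $k$th homology is finitely generated.
\end{proof}

\subsection{Proof of Theorem \ref{thm:nilp}}
Call an $\cI_g$-module \emph{small} if it is finitely generated over $\bZ$ and the action is nilpotent. Small modules are closed under subquotients and extensions. If $P'$ is normal in $P$ and $V$ is a small $P$-module then each $H_s(P';V)$ is small. This is clear when $P'$ is central and the action on $V$ is trivial, and follows in general by filtering $V$ and $P'$. By the Serre spectral sequence of $\gamma_m \to \cJ_g^m \to \cJ_g^m/\gamma_m$ it is therefore enough to show that $V_j := H_j(\gamma_m;\bZ)$ is small for $j \leq k$.

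We use induction on $m$, the case $m=1$ being Proposition \ref{prop:fg}. Let $m \geq 2$. The subgroup $Z := \gamma_{m-1}/\gamma_m$ is central in $P$; let $\mathfrak{a} \subset \bZ[Z]$ be its augmentation ideal. If $\mathfrak{q} \subset \bZ[Z]$ is a prime ideal which does not contain $\mathfrak{a}$, then Shapiro's lemma and Proposition \ref{prop:vanish}, with $c = m-1$ and $\Bbbk = \bZ[Z]_{\mathfrak{q}}$, give
$$(V_j)_{\mathfrak{q}} \cong H_j(\cI_g;\bZ[P]_{\mathfrak{q}}) = 0.$$
So each element of $V_j$ is killed by a power of $\mathfrak{a}$. As $Z$ is central, Proposition \ref{prop:fg} shows that a single power of $\mathfrak{a}$ kills $V_j$.

Finally we use induction on $j$, and the spectral sequence $H_s(Z;V_q) \Rightarrow H_{s+q}(\gamma_{m-1};\bZ)$. Its abutment is small in degree $j$, and so are its terms with $q<j$. Hence $H_0(Z;V_j) = V_j/\mathfrak{a}V_j$ is small. Each $\mathfrak{a}^i V_j/\mathfrak{a}^{i+1}V_j$ is a quotient of a finite sum of copies of this module, and only finitely many are non-zero. So $V_j$ is small. \qed

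\end{document}
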